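\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Wb}{\overline W}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rad}{rad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{known}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{conj}{Conjecture}

\title{Kontsevich cycles at the boundary of moduli space}
\author{Claude}
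\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Igusa and Mondello showed that the Kontsevich cycles are polynomials in the Miller-Morita-Mumford classes on the moduli space of smooth curves. We prove the full conjecture of Arbarello and Cornalba: the closure of every Kontsevich cycle in Kontsevich's compactification is the image of a tautological class on the moduli space of stable curves. We give a formula for this class, including all boundary terms. Conversely, the image of the whole tautological ring is generated over the $\psi$ classes by cycles of odd valent graphs.
\end{abstract}

\maketitle

\section*{Introduction}

The subject of this paper is the behavior of the Kontsevich cycles at infinity. Fix $g\ge0$ and $n\ge1$ with $2g-2+n>0$. For a partition $\mu=(\mu_1,\dots,\mu_r)$, the Kontsevich cycle $W_\mu$ in $\M_{g,n}$ consists of the metric ribbon graphs with $r$ vertices of valences $2\mu_i+3$ and all other vertices trivalent. Homology has rational coefficients. We write $\kappa_k$ for the Miller-Morita-Mumford classes as defined in \cite{AC}. The adjusted classes of \cite{I2} are $\widetilde\kappa_k=(-1)^{k+1}\kappa_k$.

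\begin{known}[Igusa \cite{I1,I2}, Mondello \cite{Mo}]
On $\M_{g,n}$ the cycle $W_\mu$ is Poincar\'e dual to a polynomial $P_\mu(\kappa)$ with leading term $|\Aut\mu|^{-1}\prod_i2^{\mu_i+1}(2\mu_i+1)!!\,\kappa_{\mu_i}$.
\end{known}

Igusa and Kleber \cite{IK} and Mondello \cite{Mo} determined the other coefficients recursively. These results do not determine intersection numbers on $W_\mu$, since those depend on its closure $\Wb_\mu$. The closure is a cycle in Kontsevich's compactification $\Mb'_{g,n}$, the target of a quotient map $\alpha:\Mb_{g,n}\to\Mb'_{g,n}$ which collapses the unmarked components of a stable curve. The original conjecture concerns this cycle.

\begin{conj}[Arbarello-Cornalba {\cite[\S2]{AC}}]
In $H_*(\Mb'_{g,n})$ we have $\Wb_\mu=\alpha_*(P_\mu(\kappa)+\beta_\mu)$, where $\beta_\mu$ is a linear combination of push-forwards, from boundary strata, of monomials in $\kappa$ classes and in the $\psi$ classes at the nodes.
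\end{conj}

Arbarello and Cornalba proved this for $\mu=(1)$ and $n>1$. In ten further cases they checked it against monomials in the $\psi$ classes, using a theorem of Di Francesco, Itzykson and Zuber \cite{DIZ}. Mondello's general formula holds relative to the boundary. His method also produces extra combinatorial cycles in the boundary, which he identifies with boundary divisors for $\mu=(1)$.

\begin{thmA}
The conjecture holds for all $g$, $n$ and $\mu$. More precisely,
\[
 \sum_\mu\Wb_\mu\,x_{\mu_1}\cdots x_{\mu_r}
 =\alpha_*\sum_{m\ge0}\frac1{m!}\la\underbrace{u|\cdots|u}_{m}\ra,
 \qquad
 u=\log U\Big(\exp\sum_{k\ge1}\hbar^{-1}x_kw_{k+1}\Big).
\]
\end{thmA}

Here $U$ is a linear map from polynomials in $w_0,w_1,\dots$ to polynomials in $\tau_0,\tau_1,\dots$, given in closed form in Theorem \ref{thm:U}. The bracket turns a monomial $\hbar^{h-1}\tau_{d_1}\cdots\tau_{d_k}$ into $k$ points which carry $\psi^{d_1},\dots,\psi^{d_k}$ and are attached to a fixed curve of genus $h$. For example,
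\[
 \Wb_1=\alpha_*(12\kappa_1-\delta),\qquad
 \Wb_2=\alpha_*\big(120\kappa_2-6\delta_\psi+\tfrac54e\big),
\]
where $\delta$ is the boundary, $\delta_\psi$ is the boundary multiplied by the sum of the two $\psi$ classes at the node, and $e$ is the class of curves with a fixed elliptic tail.

The proof applies to a larger family of cycles $w(D)$, in which odd valent vertices are allowed to sit at singular points. For this family there is a converse.

\begin{thmB}
The image in $H_*(\Mb'_{g,n})$ of the tautological ring of $\Mb_{g,n}$ is the $\QQ[\psi_1,\dots,\psi_n]$-module generated by the cycles $w(D)$.
\end{thmB}

Two main ingredients come from earlier work. The idea of adding holes to a graph and then shrinking them is Mondello's. The map $U$ is, up to normalization, the correspondence of \cite{DIZ} between matrix averages and derivatives of the Witten-Kontsevich function; a diagrammatic proof of that correspondence is in \cite{FM}. What is new is that this correspondence holds between homology classes, as Arbarello and Cornalba expected.

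The paper is arranged as follows. In the first section we define the two kinds of classes and state the main theorem which compares them. In the second section we compute the signs and volumes that appear when a graph is cut along some of its holes. In the third section we shrink holes and prove the main theorem. The difficulty there is that forgetting a point does not define a map between Kontsevich compactifications. We avoid it by showing that our differential forms vanish near the locus where this fails. The last section computes $U$ and deduces a generating function for the polynomials $P_\mu$.

\begin{enumerate}
\item Cycles in the compactification.
\item Orientations and volumes.
\item Shrinking holes.
\item Explicit formulas.
\end{enumerate}

\section{Cycles in the compactification}

\begin{enumerate}
\item Arc systems.
\item Gluing data.
\item The main theorem.
\end{enumerate}

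\subsection{Arc systems}

A \emph{marked surface} is a closed oriented surface $\Sigma$, possibly disconnected, with a finite subset $N$. Each component must meet $N$ and have negative Euler characteristic once $N$ is removed. Let $\Mb(\Sigma)$ be the corresponding product of moduli spaces of stable curves.

Let $X(\Sigma)$ be the space of systems of disjoint, essential, pairwise nonisotopic arcs with ends in $N$, each with a positive length, modulo orientation preserving homeomorphisms fixing $N$. It is a finite complex of cones modulo finite groups. The \emph{perimeter} $\ell_p$ is the total length of the arcs ending at $p$, with loops counted twice. Let $X^+(\Sigma)$ be the part where all perimeters are positive. We call $\ell\in\RR_+^N$ \emph{generic} if its coordinates are linearly independent over $\QQ$.

An arc system which cuts $\Sigma$ into disks is dual to a ribbon graph $\Gamma$ whose holes are labeled by $N$. Triangulations are dual to trivalent graphs. We write $\sigma_\Gamma(\ell)$ for the polytope of nonnegative edge lengths with perimeters $\ell$. If $l_1,\dots,l_m$ are the lengths of the sides of the hole $p$ in cyclic order, put
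\[
 \omega_p=\sum_{i<j}d(l_i/\ell_p)\wedge d(l_j/\ell_p),\qquad
 \Omega=\tfrac12\sum_p\ell_p^2\,\omega_p .
\]
If all valences are odd then $\Omega$ is symplectic on $\sigma_\Gamma(\ell)$ (Lemma \ref{lem:gauss}). Following \cite{K,AC,Mo}, we orient $\sigma_\Gamma(\ell)$ by its top power.

We use piecewise smooth forms to compute the real cohomology of these complexes. We also use the following foundational result, for which see \cite{K,L}, and the accounts in \cite{Z} and \cite[\S\S1--4]{Mo}.

\begin{thm}[Strebel, Kontsevich, Looijenga]\label{thm:strebel}
There is a continuous map $\xi:\Mb(\Sigma)\times\RR_{\ge0}^N\to X(\Sigma)$, whose perimeter is the second coordinate, with these properties.
\begin{enumerate}
\item[(a)] $\xi(C,\ell)$ is dual to the critical graph of the Strebel differential. This differential is zero on components of $C$ with no point of positive perimeter. On the other components it is the unique quadratic differential with double poles of perimeter $\ell_p$ at the points with $\ell_p>0$, at most simple poles at the remaining marked points and nodes, and disk domains which avoid those points and have dense union.
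\item[(b)] For connected $\Sigma$, $\xi$ induces a homeomorphism $\Mb'_{g,n}\times\RR_+^N\cong X^+(\Sigma)$.
\item[(c)] For positive $\ell$, and with the appropriate direction for the cyclic order, $\xi^*[\omega_p]=\psi_p$. On smooth curves $\xi$ is a homeomorphism of orbifolds onto the space of metric ribbon graphs, and $\Omega$ gives the complex orientation on trivalent cells. In particular, for generic $\ell$ the fundamental class goes to $\sum_\Gamma\sigma_\Gamma(\ell)/|\Aut\Gamma|$, summed over trivalent $\Gamma$.
\end{enumerate}
\end{thm}

From now on $S$ is a connected surface of genus $g$ with a set $P$ of $n$ marked points, and $\ell\in\RR_+^P$ is generic. We identify the homology of $\Mb'_{g,n}$ with that of $X^+(S)$, so that $\alpha=\xi(\,\cdot\,,\ell)$.

\subsection{Gluing data}

\begin{defn}
A \emph{gluing datum} $D$ consists of a surface $\Sigma$ marked by $P\sqcup Q$, a partition of $Q$ into \emph{blocks} $b$, and integers $h_b\ge0$ and $d_q\ge0$ for all blocks $b$ and points $q\in Q$. There are two conditions.
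\begin{enumerate}
\item Remove a small disk around each point of $Q$. For each block $b$, sew in a connected surface of genus $h_b$ with $|b|$ boundary circles. The result must be $S$.
\item Call $q$ \emph{forgotten} if $\{q\}$ is a block of genus $0$. Every forgotten point must have $d_q\ge1$.
\end{enumerate}
\end{defn}

A datum gives two maps. The map $\varphi:\Mb(\Sigma)\to\Mb_{g,n}$ attaches a fixed stable curve of genus $h_b$ to each block with $2h_b-2+|b|>0$, joins each two-point block of genus $0$ to form a node, and then forgets the forgotten points. The map $\Phi:X(\Sigma)\to X(S)$ deletes all arcs with an end in $Q$ and views the others in $S$. It then deletes the \emph{trivial loops}, i.e., those which have become inessential, and merges parallel arcs, adding their lengths. It is linear on each cone. Put
\[
 \tau(D)=\varphi_*\prod_{q\in Q}\psi_q^{d_q},\qquad
 w(D)=\sum_\Gamma\frac{\Phi_*\sigma_\Gamma(\ell)}{|\Aut\Gamma|}.
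\]
The sum is over ribbon graphs $\Gamma$ on $\Sigma$ with holes $P$, in which each $q\in Q$ labels its own vertex, of valence $2d_q+1$, and the other vertices are trivalent. Automorphisms preserve all labels. The sum is empty if some component of $\Sigma$ misses $P$.

Condition (2) says that no region complementary to the arcs in $S$ is a monogon. So there are no trivial loops, and $w(D)$ is a chain in $X^+(S)$. We will see that it is a cycle. Cycles of stable ribbon graphs of this general kind occur in \cite{Mo,Ba,Ha}.

\begin{lem}\label{lem:taut}
The class $\tau(D)$ is a linear combination of push-forwards from strata of monomials in $\kappa$ classes and in the $\psi$ classes at the nodes. It is a polynomial in the $\kappa$ classes if all points of $Q$ are forgotten, and is supported on the boundary otherwise.
\end{lem}

\begin{proof}
Suppose a component of $\Sigma$ becomes unstable when its $m$ forgotten points are removed. Then it has genus $0$ and its moduli space has dimension less than $m$, so $\tau(D)=0$. Otherwise we apply Faber's formula \cite[(1.12), (1.13)]{AC} on each component. It says that forgetting points which carry $\psi^{a_1+1},\dots,\psi^{a_m+1}$ leaves the other $\psi$ classes unchanged and produces the factor
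\begin{equation}\label{eq:faber}
 \sum_{s\in S_m}\ \prod_{\text{cycles }c\text{ of }s}\kappa_{\sum_{i\in c}a_i}.
\end{equation}
Finally, the class of a fixed point of $\Mb_{h,k}$ is a multiple of $\psi_1^{3h-3+k}$.
\end{proof}

\subsection{The main theorem}

Let $A_\tau=\QQ[\hbar^{\pm1},\tau_0,\tau_1,\dots]$ and $A_w=\QQ[\hbar^{\pm1},w_0,w_1,\dots]$, graded by $\deg\hbar=3$ and $\deg\tau_d=\deg w_d=d+2$. The monomial $\hbar^{h-1}\tau_{d_1}\cdots\tau_{d_k}$ stands for a block of genus $h$ with $k$ points and exponents $d_1,\dots,d_k$. Its degree is the complex codimension contributed by that block. Let $A_\tau^+$ be the span of the monomials with $h\ge0$ and degree $\ge0$. The second condition excludes only $\hbar^{-1}$ and $\hbar^{-1}\tau_0$. Define $A_w^+$ in the same way.

Monomials $f_1,\dots,f_r\in A_\tau^+$ determine a set $Q$ with its blocks and numbers $h_b,d_q$. Put
\[
 \la f_1|\cdots|f_r\ra=\sum_\Sigma\tau(D),
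\]
summed over all marked surfaces $\Sigma$ which complete these to a gluing datum. The bracket is zero if some $f_i$ is a power of $\hbar$. We extend it multilinearly. For entries in $A_w^+$ we use $w(D)$ in place of $\tau(D)$. Thus
\begin{equation}\label{eq:Wmu}
 \la\hbar^{-1}w_{\mu_1+1}|\cdots|\hbar^{-1}w_{\mu_r+1}\ra=|\Aut\mu|\,\Wb_\mu .
\end{equation}

Let $F$ be a $\QQ[\hbar^{\pm1}]$-linear map between two of these algebras with $F(1)=1$. Its \emph{cumulants} $F^c$ are the symmetric multilinear maps defined by
\[
 F(f_1\cdots f_r)=\sum_\rho\prod_{J\in\rho}F^c(f_J).
\]
Here $\rho$ runs over the set partitions of $\{1,\dots,r\}$, and $f_J$ is the list $(f_j)_{j\in J}$.

\begin{thm}\label{thm:main}
There are mutually inverse, degree preserving, $\QQ[\hbar^{\pm1}]$-linear maps $L:A_\tau\to A_w$ and $U:A_w\to A_\tau$, independent of $g$ and $n$, with the following properties. They preserve $1$, their cumulants carry entries in $A^+$ to $A^+$, and in $H_*(\Mb'_{g,n})$ we have
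\begin{align}
 \alpha_*\la f_1|\cdots|f_r\ra&=\sum_{\rho=\{J_1,\dots,J_m\}}\la L^c(f_{J_1})|\cdots|L^c(f_{J_m})\ra
 &&(f_i\in A_\tau^+),\label{eq:L}\\
 \la f_1|\cdots|f_r\ra&=\alpha_*\sum_{\rho=\{J_1,\dots,J_m\}}\la U^c(f_{J_1})|\cdots|U^c(f_{J_m})\ra
 &&(f_i\in A_w^+).\label{eq:U}
\end{align}
\end{thm}

\begin{rem}
Theorem A follows at once. Its formula is the generating function of \eqref{eq:U} for the brackets \eqref{eq:Wmu}. By Lemma \ref{lem:taut} each coefficient has the form required by the conjecture. The terms in which all points are forgotten give a polynomial in the $\kappa$ classes which is independent of $g$ and $n$ and is dual to $W_\mu$ on $\M_{g,n}$. This is $P_\mu$, since the $\kappa$ classes are algebraically independent in large genus.
\end{rem}

\section{Orientations and volumes}

\begin{enumerate}
\item Pieces.
\item The volume form as a Gauss sum.
\item Cutting a graph.
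\end{enumerate}

\subsection{Pieces}

\begin{defn}
A \emph{piece} is a connected trivalent ribbon graph $R$, possibly with legs (unpaired half-edges), whose boundary cycles are of two kinds. The \emph{holes} contain no legs and are labeled by a nonempty set $B$. The \emph{outer cycles} contain at least one leg each. Every edge must border a hole. The piece is \emph{odd} if every outer cycle has an odd number of legs.
\end{defn}

Let $R$ have genus $h$, $E$ edges and $k\ge0$ outer cycles. Let $V_i$ be the number of vertices with $i$ corners in holes. The vertices with $i=1$ are those carrying a leg. The outer cycles are disjoint simple cycles, made of the vertices with $i=1,2$. From $3(V_1+V_2+V_3)=2E+V_1$ and Euler's formula we get
\begin{equation}\label{eq:euler}
 E=V_1+3(2h-2+|B|+k).
\end{equation}
The number in parentheses is positive except when $R$ is a \emph{polygon}, i.e., a single hole with a leg at each vertex.

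We define $\sigma_R(\eps)$ for $\eps\in\RR_+^B$, and the forms $\omega_q$ and $\Omega$, using only the holes. Legs have no length, so $\sigma_R(\eps)$ is compact.

\subsection{The volume form as a Gauss sum}

Let $\Gamma$ be a ribbon graph or a piece, with $E$ edges and an ordered set of holes $B$. Let $\vartheta(\Gamma)$ be the part of degree $E$ of
\[
 \bigwedge_{p\in B}\Big(d\ell_p\wedge\exp\sum_{i<j}dl_i\wedge dl_j\Big),
\]
where $l_1,l_2,\dots$ are the sides of $p$. If $E-|B|=2m$ this is $2^m\bigwedge_pd\ell_p\wedge\Omega^m/m!$.

Let $\Delta$ be the dual ribbon graph. Its vertices are the holes, and its edges are the edges of $\Gamma$ with both sides on holes. Each boundary circle of $\Delta$ passes through some corners of holes. For a ribbon graph these circles correspond to the vertices. For a piece they correspond to the $V_3$ inner vertices and the outer cycles, and an outer cycle has the same number of corners as legs modulo $2$.

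The next lemma extends Kontsevich's computation \cite[Appendix C]{K} to pieces. The use of a quadratic form is familiar from Kasteleyn orientations \cite{CR,T}.

\begin{lem}\label{lem:gauss}
Let $\Gamma$ be a connected odd valent ribbon graph or an odd piece. Suppose that $\Delta$ has genus $h$ and $c$ boundary circles. Then $\vartheta(\Gamma)=\pm2^{h+c-1}\bigwedge_edl_e$.
\end{lem}

\begin{proof}
First we show that $\vartheta(\Gamma)\ne0$. Suppose that $v$ is a vector with $d\ell_p(v)=0$ for all $p$ and
\[
 \iota_v\sum_p\sum_{i<j}dl_i\wedge dl_j=\sum_pc_p\,d\ell_p .
\]
We must show that $v$ and the $c_p$ vanish. Assign numbers to the corners of the hole $p$ by $a_0=-c_p/2$ and $a_j=a_{j-1}+dl_j(v)$. The equation becomes $\sum(a_{j-1}+a_j)\,dl_j=0$, summed over all sides of all holes.

If an edge has only the side $j$ on a hole, this gives $a_j=-a_{j-1}$. If it has two such sides $j,j'$, we also know that $a_j-a_{j-1}=a_{j'}-a_{j'-1}$. So $a_j=-a_{j'-1}$ and $a_{j'}=-a_{j-1}$. Thus the numbers alternate in sign around each boundary circle of $\Delta$. Each circle has an odd number of corners, so all the numbers are zero.

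Next we use the identity
\[
 d\ell_p\wedge\exp\sum_{i<j}dl_i\wedge dl_j=\sum_{s\text{ odd}}\ \sum_{i_1<\dots<i_s}dl_{i_1}\wedge\dots\wedge dl_{i_s}.
\]
It shows that $\vartheta(\Gamma)$ is a sum of terms $\pm\bigwedge dl_e$. There is one term for each way of choosing a side of every edge, lying on a hole, so that each hole receives an odd number of sides. These choices form a torsor under $H=H_1(\Delta;\FF_2)$, which acts by switching sides. Fix one choice, and let $(-1)^{\mathfrak q(z)}$ be the change of sign when we switch along $z$.

List all sides, hole by hole, and count inversions. This makes $\mathfrak q$ a polynomial of degree at most two in the coordinates $z_e$. The product $z_ez_f$ occurs exactly when the two sides of $e$ separate the two sides of $f$ in the list. This rule is the intersection form of the one-vertex ribbon graph with the listed order, whose surface contains that of $\Delta$. Therefore
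\[
 \mathfrak q(z+z')=\mathfrak q(z)+\mathfrak q(z')+z\cdot z'.
\]

For a subgroup $H'\subseteq H$ put $\mathcal G(H')=\sum_{z\in H'}(-1)^{\mathfrak q(z)}$. Substituting $z+z'$ for $z$ gives
\begin{equation}\label{eq:gauss}
 \mathcal G(H)\mathcal G(H')=\sum_{z\in H}\sum_{z'\in H'}(-1)^{\mathfrak q(z)+z\cdot z'}=|H'|\sum_{z\in H'^\perp}(-1)^{\mathfrak q(z)}.
\end{equation}
If $\mathcal G(H')\ne0$ then $\mathfrak q$ vanishes on $\rad H'=H'\cap H'^\perp$, because translation by $z\in\rad H'$ multiplies the sum by $(-1)^{\mathfrak q(z)}$. Taking $H'=H$ we get $\mathcal G(H)^2=|H|\,|\rad H|=2^{2h+c-1}2^{c-1}$.
\end{proof}

The same computation compares signs.

\begin{lem}\label{lem:sign}
If $\mathcal G(H)$ and $\mathcal G(H')$ are nonzero and $H'^\perp\subseteq H'+\rad H$, then $\mathcal G(H)$ and $\mathcal G(H')$ have the same sign.
\end{lem}

\begin{proof}
We have $H'^\perp=\rad H'+\rad H$, and $\mathfrak q$ vanishes on this sum. So \eqref{eq:gauss} is positive.
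\end{proof}

\subsection{Cutting a graph}

Let $\Gamma$ be a trivalent graph with holes $P\sqcup Q$. Assume that each hole in $P$ has an edge which does not border $Q$. The edges bordering $Q$, with the other half-edges at their endpoints as legs, form a disjoint union of pieces $R_1,\dots,R_s$. Remove the pieces, and replace each outer cycle having $\nu$ legs by a vertex of valence $\nu$. This gives a possibly disconnected ribbon graph $\Gamma'$ with holes $P$.

Conversely, $\Gamma$ is recovered from $\Gamma'$ and the pieces by matching the legs of each outer cycle with the half-edges at the corresponding vertex. There are $\nu$ ways to do this at a vertex of valence $\nu$, and they differ by rotation.

\begin{prop}\label{prop:cut}
\begin{enumerate}
\item[(a)] If all the pieces are odd, then $\vartheta(\Gamma)$ is a positive multiple of $\vartheta(\Gamma')\wedge\vartheta(R_1)\wedge\dots\wedge\vartheta(R_s)$, the holes being in the same order on both sides.
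\item[(b)] If an outer cycle has an even number of legs, then rotating its matching by one step changes the sign of $\vartheta(\Gamma)$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\Gamma$ is connected. Let $\Sigma$ be its surface.

(a) Let $\Delta_P,\Delta_Q$ be the subgraphs of the triangulation $\Delta$ spanned by $P$ and $Q$. They are dual to $\Gamma'$ and to the pieces. Consider the terms of $\vartheta(\Gamma)$ in which each edge between $P$ and $Q$ chooses its side on $Q$. Their sum is the stated product, which is nonzero by Lemma \ref{lem:gauss}. They form a coset of $H'=H_1(\Delta_P;\FF_2)\oplus H_1(\Delta_Q;\FF_2)$.

The outer cycles divide $\Sigma$ into two subsurfaces, whose first homology is carried by $\Delta_P$ and $\Delta_Q$. An element of $H'^\perp$ is orthogonal to the outer cycles. By the Mayer-Vietoris sequence its class in $H_1(\Sigma;\FF_2)$ comes from $H'$. The kernel of $H\to H_1(\Sigma;\FF_2)$ lies in $\rad H$, so Lemma \ref{lem:sign} applies.

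(b) Two trivalent graphs related by flipping an edge give cones on opposite sides of a wall. By Theorem \ref{thm:strebel}(c) these cones are coherently oriented. So $\vartheta$ changes sign under a flip, if the new edge is given the name of the old one.

Suppose that the outer cycle has $\nu$ vertices with legs and $m$ other vertices. Flipping an edge of the cycle which joins vertices of different kinds exchanges their positions. Slide each leg forward in this way until it is just behind the original position of the next leg. This takes $m$ flips in all. The result is the graph with the rotated matching, except that the names of the $\nu+m$ edges of the cycle have been shifted by one step. The total sign is $(-1)^m(-1)^{\nu+m-1}=-1$.
\end{proof}

\section{Shrinking holes}

\begin{enumerate}
\item Trivial loops.
\item The limit.
\item Independence of the small perimeters.
\item Proof of Theorem \ref{thm:main} and Theorem B.
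\end{enumerate}

In this section we allow real coefficients. Theorem \ref{thm:U} will show that $L$ and $U$ are rational.

\subsection{Trivial loops}

Fix a gluing datum $D$. Write $\omega^d=\prod_{q\in Q}\omega_q^{d_q}$. Let $\theta:X(\Sigma)\to\RR_{\ge0}$ be the total length of the trivial loops. This is a continuous function.

\begin{lem}\label{lem:support}
When the perimeters at $Q$ are fixed and positive, $\omega^d$ vanishes on every cone whose arc system contains a trivial loop.
\end{lem}

\begin{proof}
It suffices to consider triangulations. The loop bounds a disk in $S$. The gluing circles cut this disk into a tree of planar regions, which come alternately from $\Sigma$ and from blocks. Take a region from $\Sigma$ which is farthest from the loop. The blocks beyond it are disks, so they are forgotten points. Let $m$ be their number. The factor of $\omega^d$ belonging to these points has degree at least $2m$.

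If the region is adjacent to the loop, then the loop bounds a disk in $\Sigma$ containing just these $m\ge1$ points. The factor depends only on the $3m-2$ arcs inside the disk, whose lengths satisfy $m$ independent perimeter conditions. So it vanishes. Otherwise the region is a sphere component of $\Sigma$ with $m+1$ marked points. Its cells have dimension $2m-4$, and again the factor vanishes.
\end{proof}

\begin{lem}\label{lem:compat}
Give $Q$ perimeter zero. If $\theta(\xi(C,\ell,0))=0$, then $\Phi\,\xi(C,\ell,0)=\alpha\varphi(C)$.
\end{lem}

\begin{proof}
Perform the gluing in the definition of $\varphi$. Let $C_0$ be a component which meets $P$. Say that a node or point of $Q$ on $C_0$ \emph{disappears} if it is forgotten, or if it attaches $C_0$ to a rational tree with no point of $P$. A pole of the Strebel differential at such a point would be a univalent vertex, and its edge would be dual to a trivial loop. So the differential is regular at the disappearing points.

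It follows that $C_0$ is stable without these points. If not, $C_0$ is rational with at most two other special points. If only one of them is in $P$, the differential has at most three poles counted with multiplicity, which is impossible. If both are in $P$, then $(g,n)=(0,2)$, which is excluded.

Hence $C$ and $\varphi(C)$ have the same components meeting $P$. By uniqueness they have the same Strebel differentials. The dual arc systems in $S$ therefore agree, after merging the parallel arcs on the two sides of a disappearing bivalent vertex.
\end{proof}

\subsection{The limit}

For a finite set $B$, exponents $d_q$ $(q\in B)$ and generic $\eps\in\RR_+^B$, put
\begin{equation}\label{eq:C}
 C_\eps(B)=\sum_R\frac{\hbar^{h-1+|B|}}{|\Aut R|}\Big(\int_{\sigma_R(\eps)}\prod_{q\in B}\omega_q^{d_q}\Big)\prod_{i=1}^k(2e_i+1)w_{e_i}.
\end{equation}
The sum is over the odd pieces with holes $B$ and $E=\sum_B(2d_q+1)$ edges. Here $h$ is the genus of $R$, and its outer cycles have $2e_1+1,\dots,2e_k+1$ legs. The terms with $k=0$ add up to an intersection number on $\Mb_{h,B}$, so they do not depend on $\eps$.

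By \eqref{eq:euler}, $C_\eps(B)$ has the same degree as $\prod_B\tau_{d_q}$. Give $\tau_d$ and $w_d$ the \emph{weight} $2d+1$, and give $\hbar$ weight $0$. By \eqref{eq:euler} again, every piece other than a polygon contributes a term of smaller weight than $\prod_B\tau_{d_q}$. For the polygon with $2d+1$ sides, Lemma \ref{lem:gauss} gives $\int\omega^d=d!/(2d)!$. So it contributes
\begin{equation}\label{eq:polygon}
 \frac{w_d}{2^d(2d-1)!!}.
\end{equation}

\begin{prop}\label{prop:limit}
Let $\eps\in\RR_+^Q$ be generic and let $\eta$ be a closed form on $X^+(S)$. Then
\begin{equation}\label{eq:limit}
 \int_{\Mb_{g,n}}\tau(D)\,\alpha^*\eta=\sum_\Gamma\frac1{|\Aut\Gamma|}\Big(\prod_i\int_{\sigma_{R_i}(\eps)}\prod_{q\in B_i}\omega_q^{d_q}\Big)\int_{\sigma_{\Gamma'}(\ell)}\Phi^*\eta .
\end{equation}
The sum is over the trivalent graphs $\Gamma$ on $\Sigma$ which can be cut as in Section 2, and whose pieces $R_i$, with holes $B_i$, are odd and have $\sum_{B_i}(2d_q+1)$ edges.
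\end{prop}

\begin{proof}
Let $\zeta$ tend to $0$ through positive values for which $(\ell,\zeta\eps)$ is generic. Put $\xi_\zeta=\xi(\,\cdot\,,\ell,\zeta\eps)$. Let $O_\zeta$ be the open set $\{\theta<\zeta\}$ in the compact slice of $X(\Sigma)$ with perimeters $(\ell,\zeta\eps)$. By Lemma \ref{lem:support}, $\omega^d$ has compact support in $O_\zeta$. On $O_\zeta$ the map $\Phi$ changes perimeters by $O(\zeta)$, so it takes values in $X^+(S)$.

The distance between $\Phi\xi_\zeta$ and $\alpha\varphi$ tends to zero uniformly on $\xi_\zeta^{-1}(O_\zeta)$. Indeed, suppose $\zeta_j\to0$ and $C_j\in\xi_{\zeta_j}^{-1}(O_{\zeta_j})$. By compactness we may assume that $C_j\to C$. Then $\theta(\xi(C,\ell,0))=0$, and by Lemma \ref{lem:compat} both maps have the limit $\alpha\varphi(C)$.

The target is a polyhedron and $\alpha\varphi$ has compact image. So for small $\zeta$ the two maps are homotopic on $\xi_\zeta^{-1}(O_\zeta)$. The class $\prod\psi_q^{d_q}$ comes from the compactly supported class $\xi_\zeta^*[\omega^d]$ on this open set. Hence Theorem \ref{thm:strebel}(c) gives
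\[
 \int_{\Mb(\Sigma)}\prod\psi_q^{d_q}\,\varphi^*\alpha^*\eta
 =\sum_\Gamma\frac1{|\Aut\Gamma|}\int_{\sigma_\Gamma(\ell,\zeta\eps)}\omega^d\wedge\Phi^*\eta ,
\]
where $\Gamma$ runs over the trivalent graphs with no trivial loops.

We take the limit of each term. For small $\zeta$ the cell is empty unless each hole in $P$ has an edge not bordering $Q$. So $\Gamma$ can be cut. Write $x$ for the edge lengths of $\Gamma'$ and $\zeta y$ for those of the pieces. The cell is given by
\[
 y\in\prod_i\sigma_{R_i}(\eps),\qquad x\in\sigma_{\Gamma'}(\ell-\zeta\beta(y)),
\]
where $\beta$ is linear. Since $\ell$ is generic, the cell is empty for small $\zeta$ unless the perimeter map of $\Gamma'$ has a linear right inverse $J$. In that case we use the coordinates $x_0=x+\zeta J\beta(y)$ and $y$. Genericity of $\ell$ shows that the domain converges to $\sigma_{\Gamma'}(\ell)\times\prod\sigma_{R_i}(\eps)$.

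The form $\omega^d$ depends only on $y$ and is independent of $\zeta$. The form $\Phi^*\eta$ depends only on $x$, so it converges uniformly to the same form in $x_0$. The limit is therefore a product of integrals as in \eqref{eq:limit}, up to sign. It vanishes unless each piece has the stated number of edges.

Our change of coordinates has positive determinant, and it takes the perimeters of $\Gamma$ to positive multiples of those of $\Gamma'$ and the pieces. So Proposition \ref{prop:cut}(a) shows that the sign is $+$ if all pieces are odd. If an outer cycle has an even number of legs, consider all of its matchings. They give the same limiting domain and the same map to $X(S)$, since the surface complementary to the arcs does not change. By Proposition \ref{prop:cut}(b) their signs alternate, so they cancel.
\end{proof}

We now collect the terms of \eqref{eq:limit}. Each $\Gamma$ gives a new datum $D'$. Its surface is that of $\Gamma'$, with one extra point for each outer cycle. Its blocks are the connected components of the surface obtained by sewing the old blocks into the holes of the pieces. Such a component has genus $h'$, where
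\[
 h'-1=\sum_b(h_b-1)+\sum_i\big(h(R_i)-1+|B_i|\big),
\]
summed over the blocks and pieces which it contains. Its degree is the sum of the degrees of those blocks. This is nonnegative, so $D'$ satisfies condition (2).

Fix a representative of each piece, with a chosen leg on each outer cycle. A graph $\Gamma$ with an identification of its pieces with these representatives is the same as a graph $\Gamma'$, with vertices labeled by the outer cycles, and a chosen half-edge at each labeled vertex. This accounts for the factors $\prod(2e_i+1)/|\Aut R|$ in \eqref{eq:C}. It shows that the right side of \eqref{eq:limit} is the integral of $\eta$ over a linear combination of chains $w(D')$.

Summing over $\Sigma$ gives the following. Until Section 3.4, equations involving the chains $w(D')$ mean equality of the integrals of all closed forms.

\begin{cor}\label{cor:bracket}
For monomials $f_1,\dots,f_r\in A_\tau^+$ with set of points $Q$ we have
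\[
 \alpha_*\la f_1|\cdots|f_r\ra=\sum_\pi\la F_{K_1}|\cdots|F_{K_m}\ra .
\]
Here $\pi$ runs over the set partitions of $Q$. The $K_j$ are the components of the graph whose vertices are the blocks $b$ and the parts $B\in\pi$, with an edge from $b$ to $B$ for each point of $b\cap B$. Finally,
\[
 F_K=\prod_{b\in K}\hbar^{h_b-1}\prod_{B\in K}C_\eps(B).
\]
\end{cor}

\subsection{Independence of the small perimeters}

\begin{lem}\label{lem:indep}
$C_\eps(B)$ is independent of $\eps$.
\end{lem}

\begin{proof}
For a monomial $\tau_d=\prod_{q\in Q}\tau_{d_q}$ put $L_\eps(\tau_d)=\sum_\pi\prod_{B\in\pi}C_\eps(B)$. By induction on $|Q|$ it is enough to show that this is independent of $\eps$. Choose one $\eps$ for each monomial. This defines an $\RR[\hbar]$-linear map $L_0:\RR[\hbar,\tau]\to\RR[\hbar,w]$. It is triangular for the weight, with nonzero diagonal entries by \eqref{eq:polygon}. So it is bijective. Corollary \ref{cor:bracket} with $r=1$ gives $\alpha_*\la f\ra=\la L_0f\ra$ for $f\in\RR[\hbar,\tau]$.

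For another $\eps$ write $L_\eps(\tau_d)-L_0(\tau_d)=L_0f$. Then $\alpha_*\la f\ra=0$ for all $g$ and $n$. We pair this with the $\psi$ classes at $P$, which are pulled back by $\alpha$. Let $Z=\exp\sum_g\hbar^{g-1}F_g(t_0,t_1,\dots)$ be the Witten-Kontsevich generating function of $\psi$ integrals. No point is forgotten in $\la f\ra$, since its blocks have positive genus. So, by the definition of the bracket,
\[
 \sum_{g,\,n\ge1}\frac{\hbar^{g-1}}{n!}\int_{\Mb_{g,n}}\la f\ra\prod_{p\in P}\Big(\sum_at_a\psi_p^a\Big)
\]
is $Z^{-1}f(\hbar\,\partial/\partial t)Z$ minus its value at $t=0$. Hence $Z^{-1}f(\hbar\,\partial/\partial t)Z$ is independent of $t$.

Suppose that $f\notin\RR[\hbar]$. Remove the part of $f$ lying in $\RR[\hbar]$ and take the lowest remaining power of $\hbar$. We obtain a nonconstant polynomial $f_0$ such that $f_0(\partial F_0/\partial t_0,\partial F_0/\partial t_1,\dots)$ is constant. But when $t_1=t_2=\dots=0$ the genus zero integrals give
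\[
 \frac{\partial^2F_0}{\partial t_a\partial t_b}=\frac{t_0^{a+b+1}}{a!\,b!\,(a+b+1)}.
\]
The Hilbert matrices $(1/(a+b+1))$ are nonsingular, so the series $\partial F_0/\partial t_a$ are algebraically independent. This is a contradiction.

Thus $L_\eps(\tau_d)-L_0(\tau_d)\in\RR[\hbar]$. The terms of $L_\eps(\tau_d)$ in $\RR[\hbar]$ come from pieces with no outer cycles, and do not depend on $\eps$. So the difference is zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Theorem B}

Define $L(\tau_d)=\sum_\pi\prod_{B\in\pi}C(B)$, where $C=C_\eps$. This map preserves degree, and it is an isomorphism of $\RR[\hbar,\tau]$ onto $\RR[\hbar,w]$. Extend it to $A_\tau$ and let $U=L^{-1}$.

Group the terms of $L(f_1\cdots f_r)$ according to the components $K$ of Corollary \ref{cor:bracket}. We see that $L^c(f_J)$ is the sum of the $F_K$ over all connected $K$ whose blocks are the $f_j$, $j\in J$. Hence $L^c$ carries $A_\tau^+$ to $A_w^+$, and Corollary \ref{cor:bracket} is \eqref{eq:L}.

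Expanding $LU(f_1\cdots f_r)=f_1\cdots f_r$ in cumulants twice gives
\begin{equation}\label{eq:chain}
 \sum_{\rho=\{J_1,\dots,J_m\}}L^c\big(U^c(f_{J_1}),\dots,U^c(f_{J_m})\big)=
 \begin{cases}f_1&r=1,\\0&r>1.\end{cases}
\end{equation}
Let the $f_i$ lie in $A_w^+$. The term with $m=1$ is $L(U^c(f_1,\dots,f_r))$. By induction on $r$, all the other terms lie in $A_w^+$. Since $U$ preserves degree and does not lower powers of $\hbar$, we get $U^c(f_1,\dots,f_r)\in A_\tau^+$. Now apply \eqref{eq:L} to each term on the right of \eqref{eq:U}. By \eqref{eq:chain} the result is $\la f_1|\cdots|f_r\ra$. This proves \eqref{eq:U}.

Next, let $D$ be a datum and let its weight be $\sum(2d_q+1)$. If every component of $\Sigma$ meets $P$, the terms of \eqref{eq:limit} in which all pieces are polygons give a nonzero multiple of $w(D)$. All other terms, for any $D$, give chains $w(D')$ of smaller weight. By induction on the weight, the $w(D)$ and the $\alpha_*\tau(D)$ span the same space of functionals on closed forms. In particular each $w(D)$ vanishes on exact forms, so it is a cycle. Our identities are therefore identities in homology. This completes the proof of Theorem \ref{thm:main}.

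The tautological ring is spanned by strata decorated with $\kappa$ and $\psi$ classes. By \eqref{eq:faber} and Lemma \ref{lem:taut}, it is generated by the $\tau(D)$ as a module over $\QQ[\psi_1,\dots,\psi_n]$. The projection formula now gives Theorem B.\qed

\section{Explicit formulas}

\begin{enumerate}
\item The matrix integral.
\item The map $U$.
\item The polynomials $P_\mu$.
\item Codimension two.
\end{enumerate}

We set $\hbar=1$ in the calculations. The powers of $\hbar$ can be restored from the grading. Put
\[
 \mathcal E_\tau(\lambda)=\exp\sum_{d\ge0}(2d-1)!!\,\tau_d\lambda^{-2d-1},\qquad
 \mathcal E_w(y)=\exp\sum_{d\ge0}2^{-d}w_d\,y^{-2d-1}.
\]

\subsection{The matrix integral}

Let $\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_M)$. Let $\mathbb E$ denote expectation for the Gaussian measure on Hermitian matrices $Y$ with density proportional to $\exp(-\frac12\tr\Lambda Y^2)$. We expand in powers of $Y$, so that each degree in the $\lambda_a$ has finitely many terms.

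\begin{lem}\label{lem:matrix}
$L\big(\prod_a\mathcal E_\tau(\lambda_a)\big)=\mathbb E\big[e^{\tr Y^3/6}\det\mathcal E_w(\Lambda-Y/2)\big]$.
\end{lem}

\begin{proof}
The Laplace transform of $\eps^{2d}/(2^dd!)$ is $(2d-1)!!\,\lambda^{-2d-1}$. So by Lemma \ref{lem:indep}, the sum of $C(B)\prod(2d_q-1)!!\,\lambda_q^{-2d_q-1}$ over all exponents $d$ is the Laplace transform of \eqref{eq:C} with $e^\Omega$ as the integrand and with no condition on $E$.

Let $R$ be an odd piece, and let $E_2=(3V_3+V_2)/2$ be the number of its edges with holes on both sides. By Lemma \ref{lem:gauss} and Euler's formula, $e^\Omega\prod d\ell_q$ is the Lebesgue measure $\prod dl_e$ times
\[
 2^{h+V_3+k-1-(E-|B|)/2}=2^{E_2-V_2-V_3-\sum e_i}.
\]
So the logarithm of the left side is a sum over odd pieces, with holes colored by $1,\dots,M$ and counted with automorphisms, of a product of the following factors:
\begin{enumerate}
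\item $2/(\lambda_a+\lambda_b)$ for an edge between holes colored $a,b$;
\item $1/\lambda_a$ for an edge between a hole colored $a$ and an outer cycle;
\item $1/2$ for each vertex without a leg;
\item $2^{-e}(2e+1)w_e$ for an outer cycle with $2e+1$ legs.
\end{enumerate}
The first factor is the propagator of $Y$. The inner vertices come from $\tr Y^3/6$. The part of an outer cycle between two consecutive legs is a term of the geometric series $(\Lambda-Y/2)^{-1}$, and the factor $2e+1$ chooses a first leg. So outer cycles come from $2^{-e}w_e\tr(\Lambda-Y/2)^{-2e-1}$. This is the Wick expansion of the logarithm of the right side.
\end{proof}

Let $T$ be the one-dimensional version of this integral, $Tf(\lambda)=\mathbb E[e^{Y^3/6}f(\lambda-Y/2)]$. Then $T(y^k)=\sum_{j\ge0}\gamma_j(k)\lambda^{k-3j}$ for all integers $k$, where
\[
 \gamma_j(k)=\sum_{m=0}^{2j}\binom km\Big(-\frac12\Big)^m\frac{(6j-2m-1)!!}{6^{2j-m}(2j-m)!}.
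\]
Thus $\gamma_0=1$ and $\gamma_1(k)=(3k^2-9k+5)/24$. Put $\Pi(\lambda)=\prod_{a<b}(\lambda_b-\lambda_a)/(\lambda_b+\lambda_a)$.

The next lemma is a form of \cite[Lemma 3]{DIZ}, and the numbers $\gamma_j$ also appear there. It identifies $L$ with their correspondence. We include the proof to fix the normalization.

\begin{lem}\label{lem:eigen}
$\Pi(\lambda)\,L\big(\prod_a\mathcal E_\tau(\lambda_a)\big)=T^{\otimes M}\big[\Pi(y)\prod_a\mathcal E_w(y_a)\big]$.
\end{lem}

\begin{proof}
Take distinct positive $\lambda_a$, and put $y=\Lambda-Y/2$ in Lemma \ref{lem:matrix}. The exponent becomes $\tr(2\Lambda y^2-\frac43y^3-\frac23\Lambda^3)$. For positive definite $y$ with eigenvalues $y_a$, listed in the same order of size as the $\lambda_a$, this is at most $\sum\Psi(\lambda_a,y_a)$, where
\[
 \Psi(\lambda,y)=2\lambda y^2-\tfrac43y^3-\tfrac23\lambda^3=-\tfrac23(y-\lambda)^2(2y+\lambda).
\]
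So the exponent has a unique maximum, at $y=\Lambda$, and it is nondegenerate. For each monomial in $w$, the Wick series is thus the asymptotic expansion, as $\Lambda$ is scaled to infinity, of an integral over the matrices with spectrum in a correspondingly scaled positive interval.

We integrate over the unitary group by the Harish-Chandra-Itzykson-Zuber formula \cite{IZ}. Together with the Jacobian $\prod_{a<b}(y_b-y_a)^2$, this turns the integral into a constant times
\[
 \prod_{a<b}(\lambda_b-\lambda_a)^{-1}\int\Pi(y)\prod_ae^{\Psi(\lambda_a,y_a)}\mathcal E_w(y_a)\,dy_a .
\]
The Gaussian normalization contributes $\prod\lambda_a^{1/2}\prod_{a<b}(\lambda_a+\lambda_b)$. This proves the identity up to a constant, which is $1$ by comparison of leading terms.
\end{proof}

\subsection{The map $U$}

Expand $\Pi$ in powers of $\lambda_a/\lambda_b$ for $a<b$. For $\mathbf k\in\ZZ^M$ let $\sQ^\tau_{\mathbf k}$ be the coefficient of $\prod\lambda_a^{-k_a}$ in $\Pi(\lambda)\prod\mathcal E_\tau(\lambda_a)$. Define $\sQ^w_{\mathbf k}$ in the same way from $\mathcal E_w$. These are Schur's $Q$-functions. They vanish if $\sum k_a<0$, and those with $k_1>\dots>k_M>0$, $M\ge0$, form a basis of the polynomial ring \cite[III.8]{Mac}.

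\begin{thm}\label{thm:U}
The map $U$ is given by the finite sums
\[
 U\big(\sQ^w_{\mathbf k}\big)=\sum_{j_1,\dots,j_M\ge0}\ \prod_{a=1}^M(-1)^{j_a}\gamma_{j_a}(k_a)\ \sQ^\tau_{(k_1-3j_1,\dots,k_M-3j_M)}.
\]
\end{thm}

\begin{proof}
Put $I_k=T(y^k)$ and $J_m(\lambda)=(-1)^mI_m(-\lambda)=\sum_j(-1)^j\gamma_j(m)\lambda^{m-3j}$. Let $b(k,m)$ be the constant term of $I_kJ_m$. We claim that $b(k,m)=\delta_{k+m,0}$.

We have $I_k\sim(2\lambda/\pi)^{1/2}\int e^{\Psi}y^k\,dy$. Integration by parts and differentiation give
\begin{align*}
 \lambda I_k&=I_{k+1}-\tfrac{k-1}4I_{k-2},& I_k'&=\big(\tfrac1{2\lambda}-2\lambda^2\big)I_k+2I_{k+2},\\
 \lambda J_m&=J_{m+1}+\tfrac{m-1}4J_{m-2},& J_m'&=\big(\tfrac1{2\lambda}+2\lambda^2\big)J_m-2J_{m+2}.
\end{align*}
The equations on the right give $(I_kJ_m/\lambda)'=2(I_{k+2}J_m-I_kJ_{m+2})/\lambda$. Taking residues, $b(k+2,m)=b(k,m+2)$. Now $b(k,m)$ vanishes unless $k+m=3j$ with $j\ge0$. On that line it is a polynomial in $k$ of period two, so it is a constant $b_j$. Compute the constant term of $\lambda I_kJ_m$ in two ways from the equations on the left, with $k+m-2=3j$. This gives $3jb_j=0$. Since $b_0=1$, the claim follows.

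Lemma \ref{lem:eigen} says that
\[
 \sum_{\mathbf m}L(\sQ^\tau_{\mathbf m})\prod_a\lambda_a^{-m_a}=\sum_{\mathbf m}\sQ^w_{\mathbf m}\prod_aI_{-m_a}(\lambda_a).
\]
Multiply by $\prod J_{k_a}(\lambda_a)$ and take the constant term. Only finitely many $\mathbf m$ contribute. By the claim the right side gives $\sQ^w_{\mathbf k}$. The left side gives $L$ applied to the sum in the theorem.
\end{proof}

\subsection{The polynomials $P_\mu$}

The following generating function solves the recursions of \cite{IK,Mo}. It is equivalent to inverting the triangular system in \cite{Mo}, so only its form may be new.

\begin{cor}\label{cor:open}
We have $\sum_\mu P_\mu(\kappa)\,x_{\mu_1}\cdots x_{\mu_r}=\exp\sum_{k\ge1}c_k\kappa_k$, where
\[
 \exp\Big(-\sum_{k\ge1}c_kz^k\Big)=\sum_{k\ge0}\frac{2^k(2k+1)!!}{k+1}\,z^k\,[v^k]\Big(1+\sum_{j\ge1}x_jv^j\Big)^{-2k-2}.
\]
\end{cor}

\begin{proof}
Put $G(t;w)=L(\exp\sum t_d\tau_d)$. Let $s_d(t)$ be the coefficient of $w_d$ in the part of $\log G$ coming from pieces with $h=0$ and $k=1$. Set $t_0=t_1=0$, so that $s_0=s_1=0$ by the grading. Apply \eqref{eq:L} with all entries equal to $\hbar^{-1}\sum t_d\tau_d$ and restrict to $\M_{g,n}$. Only forgotten points survive on the right. By \eqref{eq:faber} we get, as in \cite{KMZ},
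\[
 \exp\sum c_k\kappa_k=\sum_\mu W_\mu\prod_is_{\mu_i+1}(t),\qquad
 \exp\Big(-\sum c_kz^k\Big)=1-\sum_{k\ge1}t_{k+1}z^k .
\]
It remains to express $t$ in terms of $x_k=s_{k+1}(t)$.

Use Lemma \ref{lem:eigen} with variables $\lambda,\lambda_1,\dots,\lambda_M$ and with $w=0$. Put $t_d=(2d-1)!!\sum_a\lambda_a^{-2d-1}$. These are independent variables for $M$ large. We have $(y_a-y)/(y_a+y)=\mathcal E_{w(y)}(y_a)$, where $w_d(y)=-2^{d+1}y^{2d+1}/(2d+1)$. Applying Lemma \ref{lem:eigen} again to the last $M$ variables gives
\[
 \exp\Big(-2\sum_d\frac{t_d\lambda^{2d+1}}{(2d+1)!!}\Big)\frac{G(t+[\lambda];0)}{G(t;0)}=T\big[e^{V(y)}\big],\qquad V(y)=\log\frac{G(t;w(y))}{G(t;0)},
\]
where $[\lambda]_d=(2d-1)!!\,\lambda^{-2d-1}$.

Again set $t_0=t_1=0$. Give $\lambda$ and $y$ order $1$, and give $t_d$ order $2-2d$. By \eqref{eq:euler}, a piece contributes a term of order $6-6h-3k$ to $V$, where $k\ge1$. So the top order is $3$, and the top part is $V^{\mathrm{top}}=\sum s_dw_d(y)$. In the Wick expansion of $\log T[e^V]$ each loop lowers the order by $3$. So its part of order $3$ is the sum over trees, which is the critical value of $\Psi+V^{\mathrm{top}}$ near $y=\lambda$. On the left, the logarithm of the ratio has negative order. Hence this critical value is $-2\sum t_d\lambda^{2d+1}/(2d+1)!!$.

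The equation of the critical point, and the derivative of the critical value with respect to $\lambda$, are
\[
 \lambda=y\Big(1+\sum_{k\ge1}2^kx_ky^{2k}\Big),\qquad
 y^2=\lambda^2-\sum_{k\ge1}\frac{t_{k+1}\lambda^{2k+2}}{(2k+1)!!}.
\]
Lagrange inversion of the first equation shows that the coefficient of $\lambda^{2k+2}$ in $y^2$ is $\frac{2^k}{k+1}[v^k](1+\sum x_jv^j)^{-2k-2}$. Comparing with the second equation gives the formula.
\end{proof}

For example, if only $x_1$ is nonzero, the series is $1-12x_1z+420x_1^2z^2-25200x_1^3z^3+\cdots$. This gives
\[
 P_{1,1}=72\kappa_1^2-348\kappa_2,\qquad
 P_{1,1,1}=288\kappa_1^3-4176\kappa_1\kappa_2+20736\kappa_3 .
\]
With $\kappa_k=(-1)^{k+1}\widetilde\kappa_k$ these are the values in \cite{I2,IK}.

\subsection{Codimension two}

Theorem \ref{thm:U} gives
\begin{align*}
 U(w_2)&=12\tau_2-\tfrac12\tau_0^2,\\
 U(w_3)&=120\tau_3-6\tau_0\tau_1+\tfrac54\hbar\tau_0,\\
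 U^c(w_2,w_2)&=-840\hbar\tau_3+24\hbar\tau_0\tau_1-3\hbar^2\tau_0 .
\end{align*}
The classes of the introduction are $\delta=\frac12\la\hbar^{-1}\tau_0^2\ra$, $\delta_\psi=\la\hbar^{-1}\tau_0\tau_1\ra$ and $e=\la\tau_0\ra$. So the first two lines give the formulas stated there for $\Wb_1$ and $\Wb_2$. With $u_1=\hbar^{-1}(12\tau_2-\frac12\tau_0^2)$, the third line gives
\[
 \Wb_{1,1}=\alpha_*\Big(\tfrac12\la u_1|u_1\ra-420\kappa_2+12\delta_\psi-\tfrac32e\Big).
\]

As a check, take $(g,n)=(1,2)$. No ribbon graph of this type has a vertex of valence $7$, so $\Wb_2=0$. The classes $\kappa_2$, $\delta_\psi$ and $e$ have degrees $\frac1{24}$, $\frac{25}{24}$ and $1$, and indeed $5-\frac{25}4+\frac54=0$.

\end{document}
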